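\documentclass[12pt]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsthm, amssymb}
\usepackage{mathtools}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inner}[2]{\langle #1, #2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{Local Measurements Do Not Determine\\ Sobolev Conductivities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that measurements on a part of the boundary do not determine scalar, uniformly elliptic conductivities in $W^{1,p}$ when $p<n-1$, even if the part left out is arbitrarily small. Since full data determine conductivities in $W^{1,2}$, local data are strictly weaker than full data for $n\ge4$. The examples come from a failure of unique continuation, and they also exist in $W^{s,p}$ for $s<\frac12+\frac{n-2}{2p}$, $s\le2$ and $n\ge3$. For $p\ge n+2$ we prove that this value of $s$ is the exact threshold for unique continuation.
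\end{abstract}

In impedance imaging one applies voltages to the surface of a body $\Omega\subset\R^n$, records the resulting currents, and tries to infer the conductivity $\gamma$ inside. Throughout, $n\ge3$ and $\gamma$ is a scalar function with $0<c\le\gamma\le C$. A voltage $f\in H^{\frac12}(\partial\Omega)$ induces the potential $u$ that solves
\begin{equation}\label{eq:BVP}
\dv(\gamma\nabla u)=0,\qquad u|_{\partial\Omega}=f.
\end{equation}
The measurements are encoded in the Dirichlet-to-Neumann map $\Lambda_\gamma$, the symmetric operator with quadratic form
\begin{equation}\label{eq:DN}
\inner{\Lambda_\gamma f}{f}=\min\Big\{\int_\Omega\gamma\abs{\nabla\phi}^2 \Bigm| \phi\in H^1(\Omega),\ \phi|_{\partial\Omega}=f\Big\}.
\end{equation}
If only an open set $\Gamma\subset\partial\Omega$ is accessible, then we know this form just for $f$ supported in $\Gamma$. We call the restricted form the \textit{local data} $\Lambda_\gamma^\Gamma$.

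Calder\'on \cite{Cal} asked whether $\Lambda_\gamma$ determines $\gamma$. Sylvester and Uhlmann \cite{SU} proved that it does in the smooth class, and the Lipschitz class was reached in \cite{HT,CR}. Brown conjectured that $\gamma\in W^{1,p}$ with $p>n$ suffices; see \cite{BT}. Haberman \cite{Hab} proved uniqueness in $W^{1,n}$ for $n=3,4$. Higher dimensions were studied by Ham, Kwon and Lee \cite{HKL}, and by Ponce-Vanegas \cite{PV1,PV2}, who reached $W^{1+\frac{n-5}{2p}+,p}$ for $p\ge n$. Recently Chen, Jiang, Liu and Tao, using the boundary determination of \cite{PV2}, proved uniqueness in $W^{1,n}$ \cite{CJLT1} and then in $W^{1,2}$ \cite{CJLT2}. With full data, therefore, the required integrability does not grow with the dimension. Counterexamples have been constructed in $L^\infty$ \cite{OAI1}, and in $W^{s,p}$ for $sp<\frac12$ \cite{CJLT2}.

For smooth coefficients nothing is lost in passing to local data. Results under geometric conditions go back to \cite{KSU,Isa}, and arbitrary sets $\Gamma$ are treated in the preprint \cite{OAI2}. One may expect the same to be true in the Sobolev classes where full data suffice. Our main result says that it is not. For local data, Brown's exponent $n$ cannot be lowered by more than one.

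\begin{theorem}\label{thm:main}
Suppose that $0<s\le2$, that $1<p<\infty$, and that
\begin{equation}\label{eq:below}
sp<\max\Big\{n-1,\ \frac{n+p-2}{2}\Big\}.
\end{equation}
Let $\Omega\subset\R^n$ be a bounded Lipschitz domain, let $B$ be an open ball that meets $\Omega$ and satisfies $\partial B\not\subset\overline\Omega$, and set $\Gamma=\partial\Omega\setminus\overline B$. Then there are H\"older continuous conductivities $\gamma_1,\gamma_2\in W^{s,p}(\Omega)$ such that
\begin{equation*}
\Lambda_{\gamma_1}^\Gamma=\Lambda_{\gamma_2}^\Gamma\quad\text{and}\quad \gamma_1\ne\gamma_2\text{ on a dense open subset of }B\cap\Omega.
\end{equation*}
Both can be taken arbitrarily close to $1$ in $W^{s,p}(\Omega)\cap L^\infty(\Omega)$.
\end{theorem}

Taking a small ball centered on $\partial\Omega$, we see that uniqueness fails for every $\Gamma$ that is not dense in $\partial\Omega$. If $\Omega$ is a ball and $B$ is a slightly smaller ball that barely protrudes from it, then we measure on all of the boundary but a tiny cap, and the two conductivities differ throughout most of the body. Condition \eqref{eq:below} covers $W^{1,p}$ for $p<n-1$, and $H^2$ for $n\ge6$. In three dimensions it covers $s<\frac12+\frac1{2p}$.

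We say that $\gamma$ has the \textit{unique continuation property} in a domain if every $H^1_{\rm loc}$ solution of $\dv(\gamma\nabla u)=0$ that vanishes on a nonempty open set is identically zero. Wolff \cite{Wol} proved this property for $\gamma\in W^{1,n}$, and Liu \cite{Liu} for $\gamma\in C^{0,\frac12}$. The counterexamples of Pli\'s \cite{Pli} and Miller \cite{Mil} have matrix coefficients. Those of Koch and Tataru \cite{KT} have general drifts in $L^p$, $p<n$, and they do not directly apply to conductivities, as is pointed out in \cite{CJLT1}. Theorem~\ref{thm:main} rests on the construction behind part (A) of the next theorem.

\begin{theorem}\label{thm:UCP}
Suppose that $\Omega\subset\R^n$ is a bounded domain and that $1<p<\infty$.

{\bf (A)} If $0<s\le2$ and \eqref{eq:below} holds, then some H\"older continuous conductivity in $W^{s,p}(\Omega)$ does not have the unique continuation property.

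{\bf (B)} Every conductivity in $W^{s,p}(\Omega)$ has the unique continuation property if
\begin{equation}\label{eq:above}
sp>\max\Big\{n,\ \frac{n+p-2}{2}\Big\}.
\end{equation}
\end{theorem}

For $p\ge n+2$ the two ranges meet at $s=\frac12+\frac{n-2}{2p}$. We leave open that endpoint, and the gap between \eqref{eq:below} and \eqref{eq:above} when $p<n+2$. We do not prove that local data determine $\gamma$ under \eqref{eq:above}; part (B) only shows that the obstruction used here is absent in that range.

The passage from a failure of unique continuation to equal local data is due to Daud\'e, Kamran and Nicoleau \cite{DKN}, who applied it to Miller's anisotropic example. As in \cite{Pli,Mil,Ali,Mes}, we build a solution by gluing waves, each of which is switched off where another one dominates. The new point is that the waves may oscillate in different planes at different places, and this allows us to confine the large part of the perturbation to a sparse family of thin wires. The sum of the waves is then corrected to an exact solution by a penalization argument that needs no analysis of its nodal set. This is done in Section~\ref{sec:failure}. In Section~\ref{sec:positive} we prove (B) by Wolff's method, combined with the Stein--Tomas theorem as in \cite{Hab}.

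Joining Theorem~\ref{thm:main} with \cite[Thm.~1.4]{CJLT2}, which states that $\Lambda_\gamma$ determines every conductivity in $W^{1,2}(\Omega)$, we obtain the following dichotomy.

\begin{theorem}
For $n\ge4$ suppose that $\Omega\subset\R^n$ is a bounded Lipschitz domain and that $2\le p<n-1$. On the conductivities in $W^{1,p}(\Omega)$, the map $\gamma\mapsto\Lambda_\gamma^\Gamma$ is injective if $\Gamma=\partial\Omega$, and it is not injective if $\overline\Gamma\ne\partial\Omega$.
\end{theorem}

A list of notations closes the paper.

\section{Non-uniqueness with Local Data}\label{sec:local}

Here we deduce Theorems~\ref{thm:main} and \ref{thm:UCP}(A) from the next result, whose proof occupies Section~\ref{sec:failure}.

\begin{theorem}\label{thm:model}
Suppose that $0<s\le2$, $1<p<\infty$ and \eqref{eq:below} holds. There is $\beta>0$ with the following property. In every cube $(-R,R)^n$ there are real functions $\gamma_0$, $q$ and $v\in H^1$ such that
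\begin{equation*}
\dv(\gamma_0\nabla v)=qv,\qquad \supp v=\{x_1\le0\},
\end{equation*}
and such that $\norm{\gamma_0-1}_{C^{0,\beta}}+\norm{\gamma_0-1}_{W^{s,p}}+\norm{q}_\infty$ is as small as we wish.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:UCP}(A)]
Choose $x_*\in\partial B\setminus\overline\Omega$. Let $\mathcal I$ be the inversion $x\mapsto(x-x_*)/\abs{x-x_*}^2$ followed by a rigid motion, so that $\mathcal I(B)=\{x_1<0\}$. Let $X_*=\mathcal I(\infty)$, and let $O$ be a spherical shell centered at $X_*$ that contains $\mathcal I(\overline\Omega)$. The function $a_0(X)=\abs{X-X_*}^{2-n}$ is positive and harmonic near $\overline O$.

We apply Theorem~\ref{thm:model} in a cube that contains $\overline O$, and we solve $\dv(\gamma_0\nabla a)=qa$ in $O$ with $a=a_0$ on $\partial O$. By the Schauder estimates \cite[Sec.~8.11]{GT}, $a-a_0$ is small in $C^1(\overline O)$; in particular, $a>0$. If $s>1$, then $\Delta a=\gamma_0^{-1}(qa-\nabla\gamma_0\cdot\nabla a)$ is small in $L^p$, so $a-a_0$ is also small in $W^{2,p}_{\rm loc}(O)$. For every test function $\phi$ we have
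\begin{equation*}
\int\gamma_0a^2\nabla(v/a)\cdot\nabla\phi=\int\gamma_0\nabla v\cdot\nabla(a\phi)-\int\gamma_0\nabla a\cdot\nabla(v\phi)=0.
\end{equation*}
The map $\mathcal I$ is conformal, and $\abs{\mathcal I'}^{n-2}=a_0^{-2}\circ\mathcal I$. Hence
\begin{equation*}
\gamma_1:=(\gamma_0a^2/a_0^2)\circ\mathcal I\quad\text{and}\quad u:=(v/a)\circ\mathcal I
\end{equation*}
satisfy $\dv(\gamma_1\nabla u)=0$ in a neighborhood of $\overline\Omega$, and there the support of $u$ coincides with $\overline B$. Since $W^{s,p}\cap L^\infty$ is an algebra, $\gamma_1$ is close to $1$ in this space. The regularity of $\partial\Omega$ has not been used, so we get Theorem~\ref{thm:UCP}(A) by choosing a large ball $B$ whose boundary cuts $\Omega$.

As before, $u\in C^1$, and $u\in W^{2,p}$ if $s>1$. We set $w=1+\lambda u$ for a small $\lambda>0$, and $\gamma_2=w^2\gamma_1$. Let $f$ be real and supported in $\Gamma$. If $\phi\in H^1(\Omega)$ has trace $f$, then
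\begin{equation*}
\int_\Omega\gamma_1\abs{\nabla(w\phi)}^2=\int_\Omega\gamma_2\abs{\nabla\phi}^2+\int_\Omega\gamma_1\nabla w\cdot\nabla(\chi w\phi^2),
\end{equation*}
where $\chi$ is a smooth function that equals $1$ near $\overline B$ and vanishes on $\supp f$. The last integral is zero, because $\gamma_1\nabla w$ is bounded and divergence free, and $\chi w\phi^2\in W_0^{1,1}(\Omega)$. Since $w=1$ on $\Gamma$, multiplication by $w$ permutes the functions with trace $f$. Thus \eqref{eq:DN} gives $\inner{\Lambda_{\gamma_1}f}{f}=\inner{\Lambda_{\gamma_2}f}{f}$.
\end{proof}

\section{Failure of Unique Continuation}\label{sec:failure}

We write $x=(t,y,z)\in\R\times\R^{n-2}\times\R$ and $x'=(t,y)$. The solution will have size about $e^{U(x')}$, where $U\to-\infty$ as $t\uparrow0$; this forces $U$ to be concave in $t$ on average. A harmonic wave can nevertheless touch $e^U$ from below wherever the Hessian of $U$ has positive trace on some plane containing $\nabla U$. We arrange this away from a lattice of lines parallel to the $z$-axis, and we modify the conductivity along those lines.

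The function $\alpha\mapsto n-1+\alpha(p-n)$ takes at $0$ and $\frac12$ the two values in \eqref{eq:below}. Hence we can fix $0<\alpha<\frac12$ and $\delta>0$ so that
\begin{equation}\label{eq:parameters}
sp<(n-1)(1-4\delta)+\alpha(p-n),\qquad 8\delta\le\alpha,\qquad 2\alpha+5\delta<1.
\end{equation}
We also fix $N=7n$, and a small constant $\kappa=\kappa(n,\delta)>0$, which is constrained once in Lemma~\ref{lem:wire} and once in Lemma~\ref{lem:wave}. The frequencies are $\tau_\nu=2^\nu\tau_0$ for $\nu\ge0$. Implicit constants never depend on $\nu$ or $\tau_0$, and all the statements hold for $\tau_0$ large.

\subsection{The Lattice}

We split $(-\infty,0)$, from left to right, into consecutive intervals $J_0,I_0,J_1,I_1,\dots$ that accumulate at $0$. Here $J_0$ is a half-line, $\abs{J_\nu}=\tau_\nu^{-\delta}$ for $\nu\ge1$, and $\abs{I_\nu}\sim\tau_\nu^{-\delta}$. While we work on one interval $I=I_\nu$ we write $\tau=\tau_\nu$ and
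\begin{equation*}
\eps=\tau^{-\alpha},\qquad H=\tau^\delta,\qquad h=\frac{H}{\eps\tau},\qquad K=\eps^2\tau^{1-4\delta}.
\end{equation*}
Then $K\ge\tau^\delta$ and $Kh=\eps\tau^{-3\delta}$, and we take $\abs I$ to be a multiple of $Kh$.

The lattice consists of the points $P=(t_P,y_P)$, where $t_P$ is the midpoint of one of the intervals of length $Kh$ that tile $I$, and $y_P\in\eps^{-\frac12}Kh\,\mathbb Z^{n-2}$. Around $P$ we use the coordinates and boxes
\begin{equation*}
T=\frac{t-t_P}{h},\qquad Y=\frac{y-y_P}{\sqrt\eps\,h},\qquad Q_P(r)=\{\abs T\le r,\ \abs Y\le10r\}.
\end{equation*}
In these coordinates the lattice has spacing $K$ in $T$, and $K/\eps$ in $Y$.

Let $f(t)$ be a quadratic polynomial whose derivative goes from $\tau/2$ to $3\tau$ across $I$, so that $f''\sim\tau^{1+\delta}$. Let $L_\nu(t)$ be an affine function with slope $-\tau_\nu$. We fix the additive constants inductively: $L_0=0$ at the left end of $I_0$, $-f=L_\nu$ at the left end of $I_\nu$, and $L_{\nu+1}=-f$ at the right end.

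The concavity of $-f$ will be offset by the function
\begin{equation*}
G=-\rho^{1-\delta},\qquad \rho=\sqrt{T^2+\eta^2\abs Y^2}+\sqrt{\abs Y^2+\eta^2T^2},\qquad\eta=\frac{\delta}{24},
\end{equation*}
which is homogeneous and smooth away from the origin.

\begin{lemma}\label{lem:G}
Write $r=\abs Y$. If $r\le\abs T$, then $\partial_T^2G\gtrsim\rho^{-1-\delta}$. If $r\ge\abs T$, then $\partial_r^2G\gtrsim\rho^{-1-\delta}$.
\end{lemma}
\begin{proof}
By the symmetry between $\abs T$ and $r$ it suffices to treat $r\le\abs T$. There $\rho\le3\abs T$, $\rho_T^2\ge\frac12$, and
\begin{equation*}
\rho_{TT}=\frac{\eta^2r^2}{(T^2+\eta^2r^2)^{3/2}}+\frac{\eta^2r^2}{(r^2+\eta^2T^2)^{3/2}}\le\frac{2\eta}{\abs T}.
\end{equation*}
Thus $\partial_T^2G=(1-\delta)\rho^{-1-\delta}(\delta\rho_T^2-\rho\rho_{TT})\ge\frac\delta4(1-\delta)\rho^{-1-\delta}$.
\end{proof}

We define
\begin{equation*}
U_P(x')=-f(t)+\kappa HG(T,Y),\qquad U^\sharp=\max_PU_P.
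\end{equation*}
Since $\rho$ increases with $\abs T$ and with $\abs Y$, the maximum is attained at a point $P$ that is nearest both in $t$ and in $y$. For $t\in I$ and this $P$ we have
\begin{equation}\label{eq:nearest}
\abs T\le K/2,\qquad\abs Y\lesssim K/\eps,\qquad 0\le-f-U^\sharp\lesssim HK/\eps\le\tau^{1-\alpha}.
\end{equation}
In particular, $U^\sharp=U_P$ on $Q_P(4)$.

\subsection{The Wires}

At $P$ the function $U_P$ has a peak, which we cover with a single wave. Upstream and downstream this wave is a harmonic beam, the second one with a complex source point as in \cite{Des}. The first beam is converted into the second by a coefficient that oscillates at twice their frequency, which is the resonance of von Neumann and Wigner \cite{vNW}.

\begin{lemma}\label{lem:wire}
For each $P$ there are real smooth functions $\Phi_P(x')$ on $Q_P(4)$, and $g_P$, $W_P$ on $\R^n$, with the following properties.

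{\bf (a)} $\abs{\nabla\Phi_P}\lesssim\tau$ and $\abs{\Phi_P-U_P}\lesssim H$. Moreover, $\Phi_P\ge U_P+H/10$ on $Q_P(\frac14)$, and $\Phi_P\le U_P-H/10$ on $Q_P(4)\setminus Q_P(2)$.

{\bf (b)} $g_P$ is supported where $x'\in Q_P(4)$ and $\abs T\le\frac1{10}$. It is periodic in $z$ with period $\sim1/\tau$, and $\abs{\nabla_{x'}^j\partial_z^lg_P}\lesssim\eps(\sqrt\eps\tau)^j\tau^l$ for all $j,l\ge0$.

{\bf (c)} $W_P$ is supported where $x'\in Q_P(3)$, and
\begin{equation*}
\abs{W_P}+\tau^{-1}\abs{\nabla W_P}\lesssim e^{\Phi_P},\qquad\abs{\dv((1+g_P)\nabla W_P)}\lesssim\tau^{-N}e^{\max(\Phi_P,U_P)}.
\end{equation*}

{\bf (d)} For $x'\in Q_P(2)$ and $\sigma>0$, the set of $z$ in a unit interval at which $\abs{W_P}<\sigma e^{\Phi_P}$ has measure $O(\sigma)$.
\end{lemma}

\begin{proof}
Let $\mathcal K(\omega)=\omega^{-\frac{n-3}2}\mathrm K_{\frac{n-3}2}(\omega)$, where $\mathrm K$ is the modified Bessel function. It is classical that
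\begin{equation}\label{eq:Bessel}
\mathcal K(\omega)=\sqrt{\pi/2}\,\omega^{-\frac{n-2}2}e^{-\omega}\big(1+O(1/\abs\omega)\big)\quad\text{for }\abs{\arg\omega}\le\pi/4,\ \abs\omega\ge1,
\end{equation}
and that $e^{ikz}\mathcal K\big(k\sqrt{(x'-x_*')^2}\big)$ is harmonic in $\R^n$ away from its singularities. By analytic continuation, $x_*'$ may be complex.

We put $k=f'(t_P)/(1+\eps)$ and $\lambda=k/\tau\in[\frac13,3]$, so that $k\eps h=\lambda H$. Since $f''h^2\le1$, on $Q_P(4)$ we have
\begin{equation}\label{eq:f_expansion}
-f(t)=-f(t_P)-k(t-t_P)-\lambda HT+O(1).
\end{equation}
For $\iota=0,1$ we place $x_*'$ at $T=-100$, $Y=200i\iota\mathbf e$, where $\mathbf e\in\R^{n-2}$ is a unit vector. Then
\begin{equation*}
k\sqrt{(x'-x_*')^2}=kh(T+100)+\lambda H\frac{(Y-200i\iota\mathbf e)^2}{2(T+100)}+O(\eps H).
\end{equation*}
By \eqref{eq:Bessel} and the Cauchy estimates, a suitable multiple of the corresponding harmonic function is $e^{\Theta_\iota}$, with
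\begin{align*}
\Theta_\iota&=-f(t_P)-k(t-t_P)+ikz+\lambda H\psi_\iota(T,Y),\\
\re\psi_\iota&=1-\frac{200\iota T+\abs Y^2/2}{T+100}+o(1),
\end{align*}
and all the derivatives of $\psi_\iota$ in $(T,Y)$ are $O(1)$ on $Q_P(4)$. Let $0\le\chi(T)\le1$ be smooth, equal to $0$ for $T\le-\frac1{10}$ and to $1$ for $T\ge\frac1{10}$. We define
\begin{equation*}
\Phi_P+i\vartheta=(1-\chi)\Theta_0+\chi\Theta_1.
\end{equation*}
By \eqref{eq:f_expansion} we have $\Phi_P-U_P=\lambda H\Psi-\kappa HG+o(H)$, where
\begin{equation*}
\Psi=1+T-\frac{200\chi T+\abs Y^2/2}{T+100}.
\end{equation*}
Direct inspection gives $\Psi\ge\frac12$ on $Q_P(\frac14)$, and $\Psi\le-\frac12$ on $Q_P(4)\setminus Q_P(2)$. We require that $\kappa\abs G\le\frac1{100}$ on $Q_P(4)$, and (a) follows.

We set $e_j=e^{\Phi_P+ij\vartheta}$. The derivatives of $\log e_j$ in $t$, $y$ and $z$ are $-k+O(\eps\tau)$, $O(\sqrt\eps\tau)$ and $ijk$. Also, $\partial_t=\eps\tau H^{-1}\partial_T$ and $\nabla_y=\sqrt\eps\tau H^{-1}\nabla_Y$. Hence, for functions $A$ and $B$ of $(T,Y)$,
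\begin{equation}\label{eq:harmonics}
\dv\big(Ae^{il\vartheta}\nabla(Be_j)\big)=k^2e_{j+l}\big[(1-j(j+l))AB+\eps D_{j,l}(A,B)\big],
\end{equation}
where $D_{j,l}$ is a bilinear differential operator in $(T,Y)$ whose coefficients are $O(1)$ with all their derivatives.

Let $\mathcal S$ be the class of functions of $(T,Y)$ that vanish for $\abs T\ge\frac1{10}$ and are $O(1)$ on $Q_P(4)$ with all their derivatives. We claim that for each $m\ge1$ there are $A,B_j\in\eps\mathcal S$ and $R_j\in\eps^m\mathcal S$ such that
\begin{equation*}
g=2\re(Ae^{2i\vartheta})\quad\text{and}\quad W=2\re\Big(e_1+\sum_{j\ge3}B_je_j\Big)
\end{equation*}
satisfy $\dv((1+g)\nabla W)=2k^2\re\sum_{j\ge1}R_je_j$. The sums are finite and run over odd $j$. For $m=1$ we take $A=B_j=0$, and we use \eqref{eq:harmonics} and the harmonicity of $e_1$ for $\abs T\ge\frac1{10}$. To pass from $m$ to $m+1$ we add increments $A',B_j'\in\eps^m\mathcal S$. By \eqref{eq:harmonics}, modulo $\eps^{m+1}\mathcal S$ the new errors are
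\begin{equation*}
R_1+2A',\qquad R_3-2A'-8B_3',\qquad R_j-(j^2-1)B_j'\quad\text{for }j\ge5,
\end{equation*}
and we choose the increments so that all of them vanish. This proves the claim.

We stop when $\tau^2\eps^m\le\tau^{-N}$. To get $g_P$ we multiply $g$ by a cutoff supported in $Q_P(4)$ and equal to $1$ on $Q_P(3)$. To get $W_P$ we multiply $W$ by a cutoff supported in $Q_P(3)$ and equal to $1$ on $Q_P(2)$. By (a), the latter cutoff creates an error $O(\tau^2e^{-H/10}e^{U_P})$, so (b) and (c) hold. For fixed $x'\in Q_P(2)$, the function $e^{-\Phi_P}W_P$ of $\vartheta=kz+\text{const}$ equals $2\cos\vartheta+O(\eps)$ in $C^1$, and this gives (d).
\end{proof}

We define $\gamma_0=1+\sum g_P$, where the sum runs over the lattices of all the intervals $I_\nu$. Inside a fixed cube, the contribution of one interval is supported on a set of measure
\begin{equation*}
\lesssim K^{-1}(K/\eps)^{-(n-2)}=\eps^{-n}\tau^{-(n-1)(1-4\delta)},
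\end{equation*}
and its derivatives of order $j$ are $O(\eps\tau^j)$. By interpolation, the $p$-th power of its norm in $W^{s,p}$ is $O(\tau^{sp-\alpha(p-n)-(n-1)(1-4\delta)})$, and its norm in $C^{0,\alpha/2}$ is $O(\tau^{-\alpha/2})$. Summing over $\nu$ and using \eqref{eq:parameters}, we find that
\begin{equation}\label{eq:gamma_small}
\norm{\gamma_0-1}_{W^{s,p}}+\norm{\gamma_0-1}_{C^{0,\alpha/2}}\to0\quad\text{as }\tau_0\to\infty.
\end{equation}

\subsection{The Waves}

Write $I=[t_l,t_r]$, and let $t_-<t_+$ be the points at which $f'=\tau$ and $f'=2\tau$. Since $f'$ is affine,
\begin{equation*}
L_\nu+f\le-\frac\tau4(t-t_l)\ \text{ on }[t_l,t_-],\qquad L_{\nu+1}+f\le-\frac\tau2(t_r-t)\ \text{ on }[t_+,t_r].
\end{equation*}
On these two intervals, the respective affine function therefore satisfies
\begin{equation}\label{eq:plane_hidden}
L\le U^\sharp-H\qquad\text{at }t=t_\pm,\text{ and on the boxes }Q_P(4).
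\end{equation}
At $t_\pm$ this follows from \eqref{eq:nearest}, as $\tau\abs I\gg\tau^{1-\alpha}$. On the boxes we have $U^\sharp=-f+O(H)$, the distance to the ends of $I$ is at least $Kh/3$, and $\tau Kh\gg H$.

We can now define the envelope $U(x')$. For $t\in J_\nu$ we set $U=L_\nu$. For $t\in I_\nu$ we let $U$ be the largest of the following functions, each taken on the indicated set:
\begin{equation*}
U^\sharp\ \text{ everywhere},\quad\Phi_P\ \text{ on }Q_P(3),\quad L_\nu\ \text{ for }t\le t_-,\quad L_{\nu+1}\ \text{ for }t\ge t_+.
\end{equation*}
By \eqref{eq:plane_hidden} and Lemma~\ref{lem:wire}(a), the function $U$ is continuous, and $U>U^\sharp$ on the boxes $Q_P(\frac14)$. It follows that $\abs{\nabla U}\lesssim\tau$. By concavity, $-f\le L_\nu$ on $J_\nu$ and $-f\le L_{\nu+1}$ on $J_{\nu+1}$, so $U\ge U_P$ for $t\in J_\nu\cup I_\nu\cup J_{\nu+1}$. Finally, for $\nu\ge1$,
\begin{equation}\label{eq:decay}
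U\le-c\,\tau_\nu^{1-\delta}\qquad\text{for }t\in J_\nu\cup I_\nu.
\end{equation}

We call a smooth function $W$ a \textit{wave} if
\begin{equation}\label{eq:wave}
\abs W+\tau^{-1}\abs{\nabla W}\lesssim e^U\qquad\text{and}\qquad\abs{\dv(\gamma_0\nabla W)}\lesssim\tau^{-N}e^U.
\end{equation}
The functions $W_P$ are waves. So is the harmonic function $e^{L_\nu(t)+i\tau_\nu z}$, once it is cut off within distance $1/\tau$ outside the interval on which $L_\nu$ takes part in the definition of $U$; indeed, by \eqref{eq:plane_hidden} its error is $O(\tau^2e^{U-H})$. The remaining points are covered by the next lemma.

\begin{lemma}\label{lem:wave}
Suppose that $x_0'\in I\times\R^{n-2}$ and $U(x_0')=U^\sharp(x_0')$. Then there is a complex wave $W$, supported where $\abs{x'-x_0'}\le\tau^{-\frac12}$, such that $\abs W\gtrsim e^U$ for $\abs{x'-x_0'}\le1/\tau$.
\end{lemma}

\begin{proof}
We choose $P$ as in \eqref{eq:nearest}, so that $U(x_0')=U_P(x_0')$, and we let $T$, $Y$, $\rho$ denote the values at $x_0'$. Since $x_0'\notin Q_P(\frac14)$, we have $\frac14\le\rho\lesssim K/\eps$. We set $M=\kappa\eps\tau^2H^{-1}\rho^{-1-\delta}$. Then
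\begin{equation}\label{eq:M}
\tau^{1+2\delta}\lesssim M\lesssim\eps\tau^2/H,\qquad\text{and}\qquad\eps M\gtrsim\tau^{1+2\delta}\ \text{ if }\abs Y\le\abs T,
\end{equation}
because $\rho\lesssim K$ in the latter case. Note that $\tau^{1+2\delta}\gg f''$. At $x_0'$ the homogeneity of $G$ gives
\begin{equation}\label{eq:derivatives}
\begin{gathered}
\abs{\partial_tU_P+f'}\lesssim\eps\tau,\qquad\abs{\nabla_yU_P}\lesssim\kappa\sqrt\eps\tau,\\
\abs{\partial_t^2U_P+f''}\lesssim\eps M,\qquad\abs{\partial_t\nabla_yU_P}\lesssim\sqrt\eps M,\qquad\abs{\nabla_y^2U_P}\lesssim M,
\end{gathered}
\end{equation}
with constants that do not depend on $\kappa$.

We write $\xi=x'-x_0'$, and we work in the region $\abs{\xi_t}\lesssim(\eps M)^{-\frac12}\log\tau$, $\abs{\xi_y}\lesssim M^{-\frac12}\log\tau$. There $T$ and $Y$ change by $O(\rho(H\rho^{1-\delta})^{-\frac12}\log\tau)=o(\rho)$. The cubic remainder in Taylor's formula is thus $O(H^{-\frac12}\log^3\tau)$, and
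\begin{equation}\label{eq:Taylor}
U\ge U_P=U(x_0')+\nabla U_P(x_0')\cdot\xi+\tfrac12\mathcal H\xi\cdot\xi+O(1),\qquad\mathcal H:=\nabla^2U_P(x_0').
\end{equation}

\textit{Case 1: $\abs Y\le\abs T$.} Here the wave oscillates in $z$. We have $\frac14\le\abs T\le K/2$ and $\rho\sim\abs T$, so $\gamma_0=1$ in our region. Write $\nabla U_P(x_0')=k\theta$ with $\abs\theta=1$; then $k\sim\tau$ and $\abs{\theta_y}\lesssim\kappa\sqrt\eps$. By Lemma~\ref{lem:G} and \eqref{eq:M} we have $\partial_t^2U_P\ge c\eps M$, with $c$ independent of $\kappa$. Hence, if $\kappa$ is small enough, \eqref{eq:derivatives} gives $\mathcal H\theta\cdot\theta\gtrsim\eps M$ and $\abs{\mathcal H\theta}\lesssim\sqrt\eps M$. In the orthogonal decomposition $\xi=\xi_\parallel\theta+\xi_\perp$ we get
\begin{equation*}
\tfrac12\mathcal H\xi\cdot\xi\ge c\,\eps M\xi_\parallel^2-CM\abs{\xi_\perp}^2.
\end{equation*}
For $d=k/(4(C+1)M)$ we consider the harmonic function
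\begin{equation*}
W_0=e^{U(x_0')+ikz}\,\mathcal K(k\abs{\xi-d\theta})/\mathcal K(kd).
\end{equation*}
By \eqref{eq:M} we have $kd\gg1$ and $\abs\xi\ll d$, so $\abs{\xi-d\theta}\ge d-\xi_\parallel+\abs{\xi_\perp}^2/(4d)$. From \eqref{eq:Bessel} and \eqref{eq:Taylor} we obtain
\begin{equation*}
\abs{W_0}+\tau^{-1}\abs{\nabla W_0}\lesssim\exp\big(U-c\,\eps M\xi_\parallel^2-M\abs{\xi_\perp}^2\big).
\end{equation*}
We cut off $W_0$ where $\eps M\xi_\parallel^2+M\abs{\xi_\perp}^2\sim\log^2\tau$. The error is $O(\tau^2e^{U-c\log^2\tau})$, so the result is a wave. The lower bound is clear from \eqref{eq:Bessel}.

\textit{Case 2: $\abs Y>\abs T$.} Here the wave oscillates in the plane $\Pi\subset\R^{n-1}$ spanned by the $t$-axis and the direction of $Y$. This plane contains $\nabla U_P(x_0')$. By Lemma~\ref{lem:G}, \eqref{eq:M} and \eqref{eq:derivatives}, we have $\abs{\mathcal H}\lesssim M$, and the trace $\mu$ of $\mathcal H$ on $\Pi$ satisfies $\mu\gtrsim M$. Write $\xi=(\omega,\xi'')$ with $\omega\in\Pi\simeq\mathbb C$ and $\xi''\perp\Pi$. On $\Pi$, the linear and quadratic terms of \eqref{eq:Taylor} add up to $\re(c_1\omega+c_2\omega^2)+\mu\abs\omega^2/4$, where $\abs{c_1}\sim\tau$ and $\abs{c_2}\lesssim M$. Hence, for $C$ large, the phase
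\begin{equation*}
S=U(x_0')+c_1\omega+c_2\omega^2-CM\abs{\xi''}^2
\end{equation*}
satisfies $\re S\le U-cM\abs\xi^2+O(1)$.

We set $\ell=M^{-\frac12}$, and we look for an approximate solution $e^Sb$ in the ball $\abs\xi\le2\ell\log\tau$. We measure a function by the size of all its derivatives with respect to $\ell H^{-1}\nabla_{x'}$ and $\tau^{-1}\partial_z$. If the ball meets a wire, then $\rho\sim\abs Y\lesssim1$, the wire is the one at $P$, and $\ell H^{-1}\sqrt\eps\tau\lesssim1$. So, in all cases, $\gamma_0=1+O(\eps)$ in this sense, and $\gamma_0$ is periodic in $z$ with a period $\sim1/\tau$. We take $b$ with the same period. The conjugated operator is
\begin{equation*}
\mathcal Lb=\dv(\gamma_0\nabla b)+2\gamma_0\nabla S\cdot\nabla b+\big[\nabla\gamma_0\cdot\nabla S+\gamma_0(\nabla S\cdot\nabla S+\Delta S)\big]b.
\end{equation*}
Since $S$ is holomorphic in $\omega$ and does not depend on $z$, we have $\nabla S\cdot\nabla S+\Delta S=O(\ell^{-2}\log^2\tau)$ and $2\nabla S\cdot\nabla=4c_1\partial_{\bar\omega}+O(\ell^{-1}\log\tau)\cdot\nabla_{x'}$. Therefore, for $b=O(1)$,
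\begin{align}
\mathcal Lb&=\partial_z^2b+O(\eps\tau^2+\tau H\ell^{-1}+H^2\ell^{-2}),\label{eq:L1}\\
\mathcal Lb&=4c_1\partial_{\bar\omega}b+O(\eps\tau H\ell^{-1}+H^2\ell^{-2})\qquad\text{if }\partial_zb=0.\label{eq:L0}
\end{align}
Given a periodic $F=O(1)$ with mean $F_0$ in $z$, we solve $\partial_z^2b_1=F-F_0$ with $b_1=O(\tau^{-2})$. On a slightly smaller ball we solve $4c_1\partial_{\bar\omega}b_0=F_0$ by taking the Cauchy transform of a cutoff of $F_0$, so that $b_0=O(\tau^{-1}\ell\log\tau)$. Since $(\tau\ell)^{-1}\lesssim(\eps/H)^{\frac12}$, the estimates \eqref{eq:L1} and \eqref{eq:L0} give
\begin{equation*}
\mathcal L(b_0+b_1)=F+O(H^2\sqrt\eps)=F+O(\tau^{-\alpha/4}).
\end{equation*}
We start from $b=1$, whose error is given by \eqref{eq:L0}, and we apply this correction a bounded number of times. We reach $b=1+O(\tau^{-\alpha/4})$ with $\mathcal Lb=O(\tau^{-N})$ for $\abs\xi\le\ell\log\tau$. Cutting off $e^Sb$ where $\abs\xi\sim\ell\log\tau$, we conclude as in Case 1.
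\end{proof}

\subsection{The Exact Solution}

\begin{proof}[Proof of Theorem~\ref{thm:model}]
Let $D=(-R-1,0)\times(-R-1,R+1)^{n-1}$, and let $D_\nu$ be the part of $D$ with $t\in J_\nu\cup I_\nu$. From now on $\tau$ denotes the continuous function of $t$ that equals $\tau_\nu$ on $J_\nu$ and is affine on each $I_\nu$. Then $\abs{\nabla\log\tau}\lesssim\tau^\delta$ and $\abs t\gtrsim\tau^{-\delta}$.

For each $\nu$ we apply Lemma~\ref{lem:wave} at a maximal $\tau_\nu^{-1}$-separated set of points where $U=U^\sharp$. We add the plane waves and the functions $W_P$, and we take real and imaginary parts. The result is a family of real waves $W_j$, locally finite in $D$, of which $O(\tau^n)$ are nonzero near any point. By Lemmas~\ref{lem:wire}(d) and \ref{lem:wave}, for small $\sigma$ we have $\max_j\abs{W_j}\ge\sigma e^U$ in $D_\nu$ outside a set of measure $O(\sigma)$.

Let $v_0=\sum c_jW_j$, where the $c_j$ are independent and uniformly distributed in $[0,1]$, and let
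\begin{equation*}
Z=\{x\in D\mid\abs{v_0}<\tau^{-4n}e^U\}.
\end{equation*}
At a point where some $\abs{W_j}\ge\sigma e^U$, the probability that $\abs{v_0}<\sigma^2e^U$ is at most $2\sigma$. With $\sigma=\tau_\nu^{-2n}$ we see that the expected value of $\abs{Z\cap D_\nu}$ is $O(\tau_\nu^{-2n})$. Hence we can fix the coefficients so that $\int_Z\tau^{3n/2}\lesssim\tau_0^{-n/2}$. By the H\"older and Sobolev inequalities, $\int_Z\tau^3\phi^2\le\frac14\int\abs{\nabla\phi}^2$ for $\phi\in H_0^1(D)$, and then
\begin{equation}\label{eq:coercive}
\mathcal Q(\phi):=\int_D\gamma_0\abs{\nabla\phi}^2+\int_{D\setminus Z}\tau^3\phi^2\ge\frac14\int_D\abs{\nabla\phi}^2+\int_D\tau^3\phi^2.
\end{equation}

We put $\Xi=U-6n\log\tau$. By \eqref{eq:wave}, the error $F=\dv(\gamma_0\nabla v_0)$ is $O(e^\Xi)$. By Lax--Milgram there is $w\in H_0^1(D)$, with $\tau^{\frac32}w\in L^2$, such that
\begin{equation}\label{eq:penalized}
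-\dv(\gamma_0\nabla w)+\tau^3\ind_{D\setminus Z}\,w=F.
\end{equation}
We estimate $w$ by Agmon's method \cite{Agm}. The truncation $\Xi_m=\max(\Xi,-m)$ is bounded and Lipschitz in $D$. Testing \eqref{eq:penalized} with $e^{-2\Xi_m}w$, we find for $\phi=e^{-\Xi_m}w$ that
\begin{equation*}
\mathcal Q(\phi)=\int_DFe^{-\Xi_m}\phi+\int_D\gamma_0\abs{\nabla\Xi_m}^2\phi^2.
\end{equation*}
Since $\abs{\nabla\Xi_m}^2\lesssim\tau^2$, the last term is absorbed by \eqref{eq:coercive}. Letting $m\to\infty$ we get
\begin{equation}\label{eq:Agmon}
\norm{e^{-\Xi}\tau^{\frac32}w}_2+\norm{e^{-\Xi}\nabla w}_2\lesssim1.
\end{equation}
The zeroth order coefficient in \eqref{eq:penalized} is nonnegative, so $-\dv(\gamma_0\nabla\abs w)\le\abs F$. The local bound for subsolutions \cite[Thm.~8.17]{GT}, on balls of radius $1/\tau$, gives $\abs w\lesssim\tau^{\frac n2}e^\Xi$ in $D\cap(-R,R)^n$. As $n\ge3$, it follows that $\abs w\le\tau^{-4n-4}e^U$ there.

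We set $v=v_0+w$. Outside $Z$ we have $\abs v\ge\frac12\tau^{-4n}e^U$, so \eqref{eq:penalized} reads
\begin{equation*}
\dv(\gamma_0\nabla v)=qv,\qquad q:=\tau^3\ind_{D\setminus Z}\,\frac wv,\qquad\abs q\le\frac2{\tau_0}.
\end{equation*}
By \eqref{eq:decay}, \eqref{eq:wave} and \eqref{eq:Agmon}, we have $\abs t^{-j}(\abs v+\abs{\nabla v})\in L^2(D)$ for every $j$. Hence, after extending $v$ and $q$ by zero to $t\ge0$, we have an $H^1$ solution in the whole cube. In the half $t<0$ the function $v$ is not identically zero, $\gamma_0$ is smooth and $q$ is bounded. By the classical unique continuation theorem \cite{Aro}, $v$ vanishes on no open subset of that half. Together with \eqref{eq:gamma_small}, this proves the theorem with $\beta=\alpha/2$.
\end{proof}

\section{Unique Continuation above the Threshold}\label{sec:positive}

We now prove Theorem~\ref{thm:UCP}(B). If $p<n+2$, then \eqref{eq:above} says that $sp>n$, and the Sobolev embedding reduces the matter to $p=n+2$. So we can assume that $p\ge n+2$ and, after lowering $s$, that $s<1$. We set $\frac1r=\frac12+\frac1p$; then $\frac1r-\frac1{r'}=\frac2p$. We need the following result, which is \cite[Lemma~1]{Wol}.

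\begin{theorem}[Wolff's Lemma]
Let $\mu$ be a nonzero, finite, positive measure with compact support in $\R^n$, and let $\mathcal B$ be a convex body. Then there are points $k_j\in\mathcal B$ and disjoint convex sets $E_j$ such that $E_j$ carries at least half of the mass of $e^{k_j\cdot x}d\mu$, and $\sum_j\abs{E_j}^{-1}\ge c_n\abs{\mathcal B}$.
\end{theorem}

The second ingredient is an estimate for linear weights on small balls. The decomposition by the distance to the characteristic sphere follows \cite{HT,Hab}.

\begin{lemma}\label{lem:Carleman}
Let $\tau/2\le\abs k\le2\tau$ and $R\ge4$. Let $S$ be the convolution with a standard mollifier supported in the ball of radius $\lambda/\tau$, where $0<\lambda\le1$. If $w$, $F$ and $F_0$ are supported in a ball of radius $R/\tau$, and $e^{k\cdot x}\Delta(e^{-k\cdot x}w)=\tau\dv F+\tau^2F_0$, then
\begin{equation*}
\norm{Sw}_{r'}\le C_\lambda\,\tau^{\frac{2n}p}R^{1-\frac{n+2}p}\log R\,\big(\norm F_r+\norm{F_0}_r\big).
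\end{equation*}
\end{lemma}

\begin{proof}
By scaling we take $\tau=1$. Let $d(\xi)$ be the distance to the sphere $\{k\cdot\xi=0,\ \abs\xi=\abs k\}$, which has codimension two. For $\mu\le\frac14$ we have
\begin{equation}\label{eq:ST}
\norm{\widehat g}_{L^2(d\le\mu)}\lesssim\mu^{\frac{n+2}{2p}}\norm g_r.
\end{equation}
Indeed, for $p=\infty$ this is Plancherel's theorem. For $p=n$, the Stein--Tomas theorem \cite{Ste} in the hyperplane $k^\perp$ gives a factor $\mu^{\frac12}$, and Bernstein's inequality in the remaining variable gives $\mu^{\frac1n}$. The values in between follow by interpolation.

The symbol $(i\xi-k)^2$ has modulus $\gtrsim d(\xi)$, so its reciprocal is locally integrable and defines a fundamental solution $E$. We have $Sw=E*S(\dv F+F_0)$. On the support of $Sw$ this identity remains true if we multiply $E$ by a smooth cutoff at scale $R$. The Fourier transform of the truncated kernel is $O((R^{-1}+d)^{-1})$, because the mean of $1/d$ over the ball $B_\varrho(\xi)$ is $O((\varrho+d(\xi))^{-1})$.

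We pair $Sw$ with a function $g$ of unit norm in $L^r$, supported in $\supp Sw$. We split the frequencies into the region $d\le R^{-1}$, the dyadic regions $d\sim\mu\le\frac14$, and the rest. By \eqref{eq:ST}, the regions with $d\le\frac14$ contribute at most a constant times
\begin{equation*}
\sum_{R^{-1}\lesssim\mu\le1}\mu^{-1+\frac{n+2}p}\big(\norm F_r+\norm{F_0}_r\big).
\end{equation*}
The rest is bounded by the Hausdorff--Young inequality, since the symbol of $S$ decays rapidly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:UCP}(B)]
Since $sp>n$, the conductivity is H\"older continuous and the solutions are $C^1$. Suppose that a nonzero solution $u$ vanishes on an open set. We take a ball in that set whose boundary touches $\supp u$ inside $\Omega$, and we invert in its boundary; as in Section~\ref{sec:local}, this preserves the form of the equation and the local regularity of $\gamma$. After a similarity we can assume that $u$ is a solution in $B_2$, and that $0\in\supp u\subset\{x_n\le-c\abs x^2\}$.

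Let $v=\chi u$, where $\chi\in C_c^\infty(B_1)$ equals $1$ near $0$. On $\Sigma=\supp u\cap\supp\nabla\chi$ the coordinate $x_n$ is bounded above by a negative constant. We fix $\eta>0$ so small that, for large $\tau$, the weights
\begin{equation*}
\phi=k\cdot x+\eta\tau\abs x^2,\qquad\abs{k-\tau e_n}\le\eta\tau,
\end{equation*}
satisfy $\phi\le-c\tau$ near $\Sigma$, and $\tau/2\le\abs{\nabla\phi}\le2\tau$ in $B_2$.

As in \cite{Liu}, we divide the equation by the mollification $\gamma_\tau$ of $\gamma$ at scale $1/\tau$:
\begin{equation*}
\Delta u=-\dv\big((\gamma/\gamma_\tau-1)\nabla u\big)-\gamma\gamma_\tau^{-2}\nabla\gamma_\tau\cdot\nabla u.
\end{equation*}
We define $g=\abs v+\tau^{-1}\abs{\nabla v}$ and
\begin{equation*}
V=\big(\abs{\gamma-\gamma_\tau}+\tau^{-1}\abs{\nabla\gamma_\tau}+\tau^{-1}\big)\ind_{B_1},\qquad\text{so that}\quad\norm V_p\lesssim\tau^{-s}.
\end{equation*}
Then $\Delta v=\tau\dv F+\tau^2F_0$, with $\abs F+\abs{F_0}\lesssim Vg+\ind_\Sigma$.

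We cover $B_1$ by a grid of cubes $Q$ of side $\tau^{-\frac12}$ and center $x_Q$. The function $\phi_Q=\phi-\eta\tau\abs{x-x_Q}^2$ is affine. Let $\chi_Q$ be a cutoff to the ball $Q^*$ of center $x_Q$ and radius $\tau^{-\frac12}\log\tau$, equal to $1$ on the ball of half that radius. On $\supp\nabla\chi_Q$ we have $e^{\phi_Q}\le\tau^{-1}e^\phi$. Hence $w=\chi_Qe^{\phi_Q}v$ satisfies the hypotheses of Lemma~\ref{lem:Carleman} with $R=\tau^{\frac12}\log\tau$, and with sources that are $O(e^\phi(Vg+\ind_\Sigma))$ on $Q^*$. Moreover, $\abs w\sim e^\phi\abs v$ on $Q$, and $\norm{w-Sw}_{L^{r'}(Q)}\le C\lambda\norm{e^\phi g}_{L^{r'}(2Q)}$. The balls $Q^*$ have overlap $O(\log^n\tau)$ and $r\le r'$, so adding over $Q$ we get
\begin{equation*}
\norm{e^\phi v}_{r'}\le C_\lambda A\norm{e^\phi(Vg+\ind_\Sigma)}_r+C\lambda\norm{e^\phi g}_{r'},\qquad A:=\tau^{\frac12+\frac{3n-2}{2p}}(\log\tau)^C.
\end{equation*}
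Away from $\Sigma$ the function $v$ is a solution, and the interior Schauder estimate on balls of radius $1/\tau$ gives $\norm{e^\phi g}_{r'}\lesssim\norm{e^\phi v}_{r'}+e^{-c\tau}$. We fix $\lambda$ small enough to absorb the term $C\lambda\norm{e^\phi g}_{r'}$. Since $0\in\supp v$, for every $\varrho>0$ we have $\norm{e^\phi Vg}_r\ge c_\varrho\tau^{-1}e^{-2\varrho\tau}$, so the exponentially small terms are absorbed too. Thus, for $\tau$ large,
\begin{equation}\label{eq:Carleman}
\norm{e^\phi g}_{r'}\lesssim A\norm{e^\phi Vg}_r.
\end{equation}

We apply Wolff's lemma to $d\mu=(e^{\eta\tau\abs x^2}Vg)^r\,dx$, and to the ball $\mathcal B$ of center $r\tau e_n$ and radius $r\eta\tau$. We obtain admissible weights $\phi_j$ and disjoint sets $E_j$ with $\sum\abs{E_j}^{-1}\gtrsim\tau^n$. By H\"older's inequality and \eqref{eq:Carleman},
\begin{equation*}
\norm{e^{\phi_j}Vg}_r\lesssim\norm{e^{\phi_j}Vg}_{L^r(E_j)}\lesssim\abs{E_j}^{\frac1p}\norm V_{L^p(E_j)}\,A\norm{e^{\phi_j}Vg}_r.
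\end{equation*}
Hence $\abs{E_j}^{-1}\lesssim A^p\int_{E_j}V^p$, and summing over $j$ we arrive at
\begin{equation*}
\tau^n\lesssim\tau^{\frac{p+3n-2}2-sp}(\log\tau)^C.
\end{equation*}
As $\tau\to\infty$ this forces $sp\le\frac{n+p-2}2$, which contradicts \eqref{eq:above}.
\end{proof}

\subsection*{Notations}

\begin{itemize}
\item Sets: $B_r(x)$ is the open ball with center $x$ and radius $r$, and $B_r=B_r(0)$. The Lebesgue measure of $E$ is $\abs E$, and its indicator function is $\ind_E$.
\item Vectors: for complex vectors the product $\zeta\cdot\zeta'$ is bilinear, and $\zeta^2=\zeta\cdot\zeta$.
\item Estimates: $A\lesssim B$ and $A=O(B)$ mean that $\abs A\le CB$, with $C$ independent of the frequency $\tau$, and $A\sim B$ means that $A\lesssim B\lesssim A$. Both $A\ll B$ and $A=o(B)$ mean that $A/B\to0$ as $\tau\to\infty$. The constants $c,C>0$ may change from line to line.
\item Function spaces: $\norm\cdot_p$ is the norm of $L^p$, and $C^{0,\beta}$ is the H\"older class. $W^{s,p}(\R^n)$ is the Sobolev space for integer $s$, and the Sobolev--Slobodeckij space otherwise. On a domain it consists of restrictions, and $H^s=W^{s,2}$.
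\end{itemize}

\end{document}
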